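\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\CV}{CV}
\DeclareMathOperator{\nc}{nc}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\title{A Hadwiger theorem for rotation invariant valuations\\ on convex bodies containing the origin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify all continuous and $\SO(n)$-invariant valuations on convex bodies in $\R^n$, $n\ge3$, that contain the origin, and likewise on those that contain it in their interior. No translation invariance, polynomiality or homogeneity is assumed. These valuations are parametrized by one function of one variable and $n-1$ functions of two variables from explicit classes. In the homogeneous case we obtain an integral formula with uniquely determined continuous densities.
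\end{abstract}

\section{Introduction}

Let $\K^n$ be the space of non-empty compact convex subsets of $\R^n$ with the Hausdorff metric. A real-valued functional $\mu$ on a subfamily of $\K^n$ is a \emph{valuation} if
\begin{align*}
\mu(K\cup L)+\mu(K\cap L)=\mu(K)+\mu(L)
\end{align*}
whenever all four sets belong to the family. We assume $n\ge3$ throughout.

By Hadwiger's theorem, the continuous, translation and rotation invariant valuations on $\K^n$ are spanned by the intrinsic volumes. Once translation invariance is dropped, the origin is distinguished, and the standard domains are the family $\K^n_o$ of bodies containing the origin and the family $\K^n_{(o)}$ of bodies containing it in their interior. The $\mathrm{SL}(n)$-invariant valuations on $\K^n_{(o)}$ were classified by Ludwig and Reitzner \cite{LR} and by Haberl and Parapatits \cite{HP}. The class of $\SO(n)$-invariant valuations is much larger. It contains the intrinsic volumes of a body and of its polar, the dual quermassintegrals and the $L_p$ surface areas. The corresponding class on star bodies is understood by work of Klain \cite{Kl} and of Villanueva and Tradacete \cite{Vi,TV}.

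For convex bodies, the problem of describing all continuous rotation invariant valuations was formulated by Alesker \cite{Al}. He classified the \emph{polynomial} ones, for which $x\mapsto\mu(K+x)$ is a polynomial of degree bounded independently of $K$.

\begin{theorem}[\cite{Al} Theorem B]\label{thm:Alesker}
For every continuous, polynomial, $\SO(n)$-invariant valuation $\mu$ on $\K^n$ there are polynomials $f_0,\dots,f_{n-1}$ in two variables such that
\begin{align*}
\mu(K)=\sum_{j=0}^{n-1}\int_{\R^n\times S^{n-1}}f_j(|x|^2,\langle x,u\rangle)\,d\Theta_j(K;x,u),
\end{align*}
where $\Theta_j(K;\cdot)$ is the $j$th support measure of $K$.
\end{theorem}

For general continuous valuations, \cite[Theorem A]{Al} (see also the erratum) is a statement about approximation by polynomial ones, and it does not say which limits occur. The recent Hadwiger theorems on the sphere \cite{KnSphere,WW} and on hyperbolic space \cite{KnHyp} concern transitive groups and lead to finite dimensional spaces. Infinite dimensional spaces of invariant valuations were determined by Colesanti, Ludwig and Mussnig \cite{CLM} for convex functions, and in \cite{KnZonal,BHO} for zonal valuations on convex bodies. These results assume a form of translation invariance, and their densities depend on a single variable.

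In this article we classify the continuous $\SO(n)$-invariant valuations on $\K^n_{(o)}$ and on $\K^n_o$ without further assumptions. We denote the two spaces by $\CV_{(o)}$ and $\CV_o$. Since $\K^n_{(o)}$ is dense in $\K^n_o$, we may regard $\CV_o$ as a subspace of $\CV_{(o)}$.

The result is simplest for homogeneous valuations. Call a body \emph{smooth} if its support function $h$ is of class $C^\infty$ on $S^{n-1}$ and $Q:=\nabla^2h+h\,\mathrm{Id}$ is positive definite, where $\nabla$ is the covariant derivative of the sphere. Its boundary point with outer normal $u$ is $x(u)=h(u)u+\nabla h(u)$. We write
\begin{align*}
p=h,\qquad q=|\nabla h|,\qquad r=|x|=\sqrt{p^2+q^2}.
\end{align*}
For a symmetric endomorphism $M$ of $T_uS^{n-1}$ let $[M]_k$ be the $k$th elementary symmetric function of its eigenvalues. Where $q>0$, let $[M]_k^\perp$ be the same function of the compression of $M$ to $\nabla h^\perp\subset T_uS^{n-1}$. Integrals involving $[\,\cdot\,]^\perp_k$ are taken over $\{q>0\}$.

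\begin{theorem}\label{thm:homogeneous}
Let $s\in\R$. For every $c\in\R$ and $\zeta_0,\dots,\zeta_{n-2}\in C((0,1])$ with $\zeta_k(1)=0$ there is a unique $\mu\in\CV_{(o)}$ such that
\begin{align*}
\mu(K)=c\int_{S^{n-1}}h^s\,du+\sum_{k=0}^{n-2}\int_{S^{n-1}}r^{s-k}\zeta_k\Big(\frac hr\Big)[\nabla^2h]_k^\perp\,du
\end{align*}
for all smooth $K\in\K^n_{(o)}$. Every $\mu\in\CV_{(o)}$ that is homogeneous of degree $s$ has this form, with uniquely determined $c,\zeta_0,\dots,\zeta_{n-2}$. A non-constant valuation of this form belongs to $\CV_o$ if and only if $s>0$ and, for all $k$,
\begin{align}\label{eq:CLM}
\lim_{t\to0}t\zeta_k(t)=0\quad\text{and}\quad\int_t^1\zeta_k(y)\,dy\ \text{ has a finite limit as }t\to0.
\end{align}
\end{theorem}

The conditions \eqref{eq:CLM} are those that define the class $D^n_{n-1}$ of singular densities in \cite{CLM}.

Without homogeneity the densities need not be functions, so we work with their primitives. Let $W=\{(p,r):0<p\le r\}$ and $\psi(p,r)=\arccos(p/r)$. For a smooth body, $\psi$ is the angle between $x(u)$ and $u$. A \emph{staircase} is a path $\gamma$ in $W$ made of finitely many horizontal segments, along which $p$ increases, and vertical segments, along which $r$ increases. Constant paths are allowed. A staircase is \emph{complete} if it ends on the diagonal $p=r$. For $A:W\to\R$ let $S(A,\gamma)$ be the sum of the increments of $A$ along the horizontal segments of $\gamma$. The \emph{length} of $\gamma$ is
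\begin{align*}
\ell(\gamma):=-S(\psi,\gamma)=\int_\gamma\frac{dp}{\sqrt{r^2-p^2}}.
\end{align*}
For $0\le a<b$ let $\Gamma_{a,b}$ be the set of staircases of length at most $2$ in $W_{a,b}:=\{(p,r)\in W:a\le p,\ r\le b\}$, and put
\begin{align*}
|A|_{a,b}:=\sup_{\gamma\in\Gamma_{a,b}}|S(A,\gamma)|,\qquad
\|A\|_{k,a,b}:=\sup_{\substack{\gamma\in\Gamma_{a,b}\text{ complete}\\ \ell(\gamma)>0}}\frac{|S(A,\gamma)|}{\ell(\gamma)^{k+1}}.
\end{align*}
For $0\le k\le n-2$ let $D_k$ be the space of all $A\in C(W)$ that vanish on the diagonal and satisfy, for all $0<a<b$:
\begin{enumerate}
\item[(D1)] $\|A\|_{k,a,b}<\infty$, and $S(A,\gamma)=o(\ell(\gamma)^{k+1})$ as $\ell(\gamma)\to0$, uniformly over complete $\gamma\in\Gamma_{a,b}$;
\item[(D2)] $|A_\lambda-A|_{a,b}\to0$ as $\lambda\downarrow1$, where $A_\lambda(p,r):=A(p,\lambda r)$.
\end{enumerate}
Let $D_k^0$ consist of those $A\in D_k$ that satisfy, for all $b>0$, condition (D1) with $a=0$ and
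\begin{enumerate}
\item[(D3)] $S(A,\gamma)\to0$ as $\max_\gamma p\to0$, uniformly over $\gamma\in\Gamma_{0,b}$.
\end{enumerate}
We topologize $D_k$ by the seminorms $\|\cdot\|_{k,a,b}$ with $a>0$, and $D^0_k$ by those with $a=0$. Both spaces contain the space $D^\infty$ of smooth functions $A$ such that, for some $\delta>0$, $A=0$ where $\psi<\delta$ and $\partial_pA=0$ where $p<\delta$. For $A\in D^\infty$ there is a valuation $V_k(A)\in\CV_o$ with
\begin{align}\label{eq:defVk}
V_k(A)[K]=\int_{S^{n-1}}\partial_pA(p,r)\,q^{1-k}[\nabla^2h]_k^\perp\,du
\end{align}
for smooth $K\in\K^n_{(o)}$, see Lemma \ref{lem:forms}. Here $q^{-k}[\nabla^2h]^\perp_k$ is the $k$th elementary symmetric function of the principal curvatures of the level sets of $h$. Finally, let $B^n$ be the unit ball, let $\K_{a,b}:=\{K:aB^n\subset K\subset bB^n\}$, and let $\|\mu\|_{a,b}$ be the supremum of $|\mu|$ on $\K_{a,b}$.

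\begin{theorem}\label{thm:main}
Each $V_k$ extends uniquely to a continuous linear map $D_k\to\CV_{(o)}$, and
\begin{align*}
V:C((0,\infty))\oplus D_0\oplus\dots\oplus D_{n-2}&\to\CV_{(o)},\\
V(c,A_0,\dots,A_{n-2})[K]&:=\int_{S^{n-1}}c(h_K)\,du+\sum_{k=0}^{n-2}V_k(A_k)[K],
\end{align*}
is a topological isomorphism. It restricts to a topological isomorphism of $C([0,\infty))\oplus D^0_0\oplus\dots\oplus D^0_{n-2}$ onto $\CV_o$. There is a constant $C$, depending only on $n$, such that $\mu=V(c,A_0,\dots,A_{n-2})$ satisfies
\begin{align}\label{eq:equivalence}
C^{-1}\|\mu\|_{a,b}\le\sup_{[a,b]}|c|+\sum_{k=0}^{n-2}\|A_k\|_{k,a,b}\le C\|\mu\|_{a,b}
\end{align}
for all $0<a<b$, and also for $a=0$ if $\mu\in\CV_o$.
\end{theorem}

For example, $A(p,r)=f(p)g(r)$ belongs to every $D_k^0$ if $f\in C_c((1,2))$ and $g\in C^1_c((3,4))$, by \eqref{eq:byParts} below. So $\partial_pA$ need not even be a measure.

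\begin{corollary}\label{cor:revolution}
A valuation in $\CV_{(o)}$ is determined by its values on bodies of revolution whose axis passes through the origin.
\end{corollary}

Every $\mu\in\CV_o$ extends to $\K^n$ by $K\mapsto\mu(\conv(K\cup\{0\}))$. Hence Theorem \ref{thm:main} describes exactly the restrictions to $\K^n_o$ of the continuous $\SO(n)$-invariant valuations on $\K^n$. We do not classify the valuations on $\K^n$ that vanish on $\K^n_o$, so this part of Alesker's problem is left open.

The strategy is taken from Knoerr's proof \cite{KnSing} of the Hadwiger theorem on convex functions. There, valuations given by invariant differential forms are estimated by an explicit norm of their densities, using Stokes' theorem and the positivity of curvature measures. The singular valuations are obtained by completion, and the densities are recovered from a family of test functions. In our setting the orbit space of the sphere bundle is two dimensional, and both estimates require new arguments. For the upper bound we construct vector fields on the sphere along which $p$ and $r$ both increase, and we integrate by parts against the value function of an optimization problem over staircases, as in dynamic programming. For the lower bound we turn a staircase into a small dent in a ball and place many copies of this dent on the same ball.

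\subsection{Plan of this article}
Section \ref{sec:prelim} collects facts on convex bodies and shows that $D_k$ and $D_k^0$ are completions of $D^\infty$. The differential forms and vector fields are introduced in Section \ref{sec:forms}. In Section \ref{sec:singular} we prove \eqref{eq:equivalence} and construct the valuations $V_k(A)$. Section \ref{sec:classification} shows that there are no others and treats the homogeneous case.

\section{Preliminaries}\label{sec:prelim}

The letter $C$ denotes positive constants that depend only on $n$, unless a subscript indicates otherwise. We set $m:=n-2$.

\subsection{Valuations on convex bodies}

Our reference for convex bodies is \cite{Sch}. The sets $\K_{a,b}$ are compact. The spaces $\CV_{(o)}$ and $\CV_o$ are Fr\'echet spaces with respect to the seminorms $\|\cdot\|_{a,b}$ with $a>0$ and with $a=0$, respectively.

If $K\cup L$ is convex, then $h_{K\cup L}=\max(h_K,h_L)$ and $h_{K\cap L}=\min(h_K,h_L)$. Thus $K\mapsto\int c(h_K)\,du$ is a continuous valuation for every continuous $c$. The body $\conv(K\cup aB^n)=\bigcup_{x\in K}\conv(\{x\}\cup aB^n)$ has support function $\max(h_K,a)$. So this operation is continuous, and it commutes with union and intersection whenever $K\cup L$ is convex.

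We call $K\in\K^n_{(o)}$ \emph{regular} if it is smooth and $\{\nabla h=0\}$ is a null set. The regular bodies with $a<h<b$ are dense in $\K_{a,b}$. Indeed, the smooth bodies with $a<h<b$ are dense, and their support functions can be approximated in $C^2$ by polynomials that are not constant on $S^{n-1}$.

For every smooth $(n-1)$-form $\omega$ on $\R^n\times S^{n-1}$, integration over the normal cycle defines a continuous valuation $K\mapsto\nc(K)[\omega]$ on $\K^n$, see \cite{AF}. If $K$ is smooth, then $\nc(K)$ is parametrized by $u\mapsto(x(u),u)$, and $\Theta_j(K;\cdot)$ is a constant multiple of the image of $[Q]_j\,du$ under this map.

\subsection{The classes $D_k$}

Along a staircase, $\psi$ increases on vertical segments and decreases at unit rate with respect to $\ell$ on horizontal segments. Therefore
\begin{align}\label{eq:psi}
\Var_\gamma\psi\le2\ell(\gamma)+\max_\gamma\psi,\qquad\text{and}\qquad \max_\gamma\psi\le\ell(\gamma)\ \text{ if $\gamma$ is complete}.
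\end{align}
A staircase in $W_{a,b}$ ending at $z$ can be completed inside $W_{a,b}$ by a horizontal segment of length $\psi(z)$. If $A$ vanishes on the diagonal, its increment along this segment is $-A(z)$. If $G$ and $\partial_rG$ are continuous and $\gamma$ runs from $z_0$ to $z_1$, then
\begin{align}\label{eq:byParts}
S(G,\gamma)=G(z_1)-G(z_0)-\int_\gamma\partial_rG\,dr.
\end{align}

\begin{lemma}\label{lem:long}
Let $0<\epsilon\le\pi/2$. Every staircase $\gamma$ in $W_{a,b}\cap\{\psi\le\epsilon\}$ satisfies
\begin{align*}
|S(A,\gamma)|\le C\|A\|_{k,a,b}\,\epsilon^k(\epsilon+\ell(\gamma)).
\end{align*}
In particular, $|A|_{a,b}\le C\|A\|_{k,a,b}$.
\end{lemma}
\begin{proof}
Cut $\gamma$ into at most $1+4\ell(\gamma)/\epsilon$ pieces of length at most $\epsilon/4$. By completing a piece, we write its sum as the difference of the sums over two complete staircases of length at most $5\epsilon/4<2$.
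\end{proof}

\begin{lemma}\label{lem:completion}
$D_k$ and $D^0_k$ are Fr\'echet spaces, and $D^\infty$ is dense in both.
\end{lemma}
\begin{proof}
The inclusion $D^\infty\subset D_k^0$ follows from \eqref{eq:psi} and $S(A,\gamma)=\int_\gamma\partial_pA\,dp$. Since $|A|\le\|A\|_{k,a,b}\psi^{k+1}$ on $W_{a,b}$, a Cauchy sequence converges locally uniformly to a continuous function, and then it converges to this function in each seminorm. Stretching a staircase in the $r$-direction does not increase its length, so $|A_\lambda|_{a,b}\le|A|_{a,\lambda b}$ for $\lambda\ge1$. With Lemma \ref{lem:long}, this shows that (D1), (D2) and (D3) pass to the limit.

To prove density, let either $A\in D_k$ and $a>0$, or $A\in D_k^0$ and $a=0$.

\emph{Step 1: cutting off near the diagonal.} Let $G\in C(W)$ vanish on the diagonal, and let $g$ be a smooth function of $\psi$. For a staircase $\gamma$ with endpoint $z_1$, let $F(z)$ be the sum of $G$ over the part of $\gamma$ up to $z$. Integration by parts for Riemann--Stieltjes integrals gives $S(gG,\gamma)=g(z_1)F(z_1)-\int_\gamma F\,dg+\int G\,dg$, where the last integral is over the horizontal segments. Hence
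\begin{align}\label{eq:multiplier}
|S(gG,\gamma)|\le\big(\max_\gamma|g|+2\Var_\gamma g\big)\max_\gamma\max(|F|,|G|).
\end{align}
Fix a smooth function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and put $\chi_\delta=\chi(\psi/\delta)$ for $0<\delta<1/2$. This function vanishes on complete staircases of length at most $\delta$. So \eqref{eq:psi} and \eqref{eq:multiplier} give
\begin{align}\label{eq:cutoff}
\|\chi_\delta G\|_{k,a,b}\le C_\delta|G|_{a,b}.
\end{align}

Next we show that $\|(1-\chi_\delta)A\|_{k,a,b}\to0$ as $\delta\to0$. Let $\eta(\delta)$ be the supremum of $|S(A,\gamma)|/\ell(\gamma)^{k+1}$ over complete $\gamma\in\Gamma_{a,b}$ with $0<\ell(\gamma)\le4\delta$. It tends to $0$ by (D1). Let $\gamma\in\Gamma_{a,b}$ be complete of length $L$. If $L\le\delta$, then $1-\chi_\delta=1$ on $\gamma$. If $L>\delta$, cut $\gamma$ into at most $2L/\delta$ pieces of length at most $\delta$. From each piece discard everything after the last point with $\psi\le2\delta$, or the whole piece if there is no such point. The function $1-\chi_\delta$ vanishes on the discarded parts, and $\psi\le3\delta$ on the remaining ones. By \eqref{eq:psi} and \eqref{eq:multiplier}, each of these contributes at most $C\eta(\delta)\delta^{k+1}$. In both cases $|S((1-\chi_\delta)A,\gamma)|\le C\eta(\delta)L^{k+1}$.

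\emph{Step 2: smoothing.} Put $a'=a$ if $a>0$, and let $a'>0$ be small if $a=0$. Define a continuous function on $\R\times(0,\infty)$ by $A'(p,r)=A(\max(p,a'),\max(r,a'))$ for $p\le r$ and $A'(p,r)=0$ for $p\ge r$. The sum $S(A',\gamma)$ is the sum of $A$ over the part of $\gamma$ in $\{p\ge a'\}$. So $|A-A'|_{a,b}$ is zero if $a>0$, and is arbitrarily small by (D3) if $a=0$. Similarly, $|A'_\lambda-A'|_{a,b}\le|A_\lambda-A|_{a',b}$.

Let $A''=\int A'_\lambda\,\rho(\lambda)\,d\lambda$, where $\rho$ is a smooth probability density supported in $(1,2)$ and close to $1$. Then $|A''-A'|_{a,b}$ is small by (D2), and $A''$ and $\partial_rA''$ are continuous. Mollifying $A''$ in $p$ gives a smooth function $A'''$, and $|A'''-A''|_{a,b}$ is small by \eqref{eq:byParts}. Put $G(p,r)=A'''(p,r)-A'''(r,r)$, which has the same sums as $A'''$. Then $G$ vanishes on the diagonal and for $r<a'/2$, and $\partial_pG=0$ for $p<a'/2$. Hence $\chi_\delta G\in D^\infty$, and by \eqref{eq:cutoff}
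\begin{align*}
\|A-\chi_\delta G\|_{k,a,b}\le\|(1-\chi_\delta)A\|_{k,a,b}+C_\delta|A-G|_{a,b}.
\end{align*}
Choosing first $\delta$ and then $G$ makes the right hand side arbitrarily small.
\end{proof}

\section{Invariant differential forms and vector fields}\label{sec:forms}

\subsection{The valuations $V_k$ as integrals over the normal cycle}

\begin{lemma}\label{lem:forms}
For $A\in D^\infty$ and $0\le k\le m$ there is a unique $V_k(A)\in\CV_o$ that satisfies \eqref{eq:defVk} for all smooth $K\in\K^n_{(o)}$.
\end{lemma}
\begin{proof}
On $\R^n\times S^{n-1}$ put $p=\langle x,u\rangle$, $r=|x|$ and $q=|x-pu|$. Where $q>0$, let $w=(x-pu)/q$ and
\begin{align*}
\tau_k=\frac1{k!(m-k)!}\det(u,w,\underbrace{dw,\dots,dw}_{k},\underbrace{du,\dots,du}_{m-k}).
\end{align*}
The form $\omega=\partial_pA(p,r)\,dp\wedge\tau_k$ is supported in $\{p\ge\delta,\ \psi\ge\delta\}$ for some $\delta>0$. So it extends by zero to a smooth $\SO(n)$-invariant form, and we set $V_k(A)[K]=\nc(K)[\omega]$. For a smooth body, $w=\nabla h/q$. Complete $u,w$ to a positive orthonormal basis by $e_1,\dots,e_m$. The forms $dp$, $\langle du,e_i\rangle$ and $\langle dw,e_i\rangle$ pull back to the $1$-forms on $S^{n-1}$ dual to $qw$, $e_i$ and $q^{-1}\nabla^2h\,e_i$. This gives \eqref{eq:defVk}. Uniqueness holds because smooth bodies are dense.
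\end{proof}

\subsection{Monotone vector fields}

Let $K$ be regular. The Newton tensors of $Q$ are defined by $T_0=\mathrm{Id}$ and $T_{j+1}=[Q]_{j+1}\mathrm{Id}-QT_j$. They satisfy
\begin{align*}
\tr T_j=(n-1-j)[Q]_j,\qquad\tr(QT_j)=(j+1)[Q]_{j+1},\qquad\langle T_j\nabla h,\nabla h\rangle=q^2[Q]_j^\perp,
\end{align*}
and they are divergence free because $Q$ is a Codazzi tensor, compare \cite{Re}. For $0\le j\le m$ let $X_j=T_j\nabla h$. We write $X(f)$ for the derivative of $f$ along $X$. Since $\nabla p=\nabla h$ and $r\nabla r=Q\nabla h$,
\begin{equation}\label{eq:X}
\begin{gathered}
\Div X_j=(j+1)[Q]_{j+1}-(n-1-j)p[Q]_j,\\
X_j(p)=q^2[Q]_j^\perp,\qquad rX_j(r)=q^2\big([Q]_{j+1}-[Q]_{j+1}^\perp\big).
\end{gathered}
\end{equation}
The last two identities play the role of the relation $r^2\kappa_i=\gamma\wedge\tau_i+\beta\wedge\tau_{i-1}$ in \cite{KnSing}. On $\{q>0\}$ define
\begin{align*}
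\alpha_j=r^{-j}[Q]^\perp_j,\qquad\beta_j=p\,r^{-j-2}\big([Q]_{j+1}-[Q]^\perp_{j+1}\big),\qquad\Lambda=\sum_{j=0}^m(\alpha_j+\beta_j),
\end{align*}
so that $\alpha_{m+1}=\beta_{-1}=0$. These functions are non-negative, since $[Q]_j^\perp$ and $[Q]_{j+1}-[Q]^\perp_{j+1}$ are sums of principal minors of $Q$. Put $t=p/r=\cos\psi$ and $Z_j=r^{-j-1}X_j$. Then \eqref{eq:X} becomes
\begin{equation}\label{eq:Z}
\begin{gathered}
\Div Z_j=(j+1)(\alpha_{j+1}+t\beta_j)-(n-1-j)(t\alpha_j+\beta_{j-1}),\\
Z_j(p)=q\alpha_j\sin\psi\ge0,\qquad Z_j(r)=\frac{q^2}p\beta_j\ge0,\qquad Z_j(\psi)=(\beta_j-\alpha_j)\sin\psi.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:mass}
Every regular body satisfies $\int_{S^{n-1}}\Lambda\,du\le C$.
\end{lemma}
\begin{proof}
The field $(2-t)Z_j$ is smooth on $S^{n-1}$, and almost everywhere
\begin{align*}
\Div((2-t)Z_j)=(2-t)\Div Z_j+(1-t^2)(\beta_j-\alpha_j)\ge\alpha_{j+1}+\beta_j-2n(\alpha_j+\beta_{j-1}).
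\end{align*}
Hence $\int(\alpha_{j+1}+\beta_j)\le2n\int(\alpha_j+\beta_{j-1})$. As $\alpha_0+\beta_{-1}=1$, the claim follows by induction.
\end{proof}

\section{Singular valuations}\label{sec:singular}

\subsection{An upper bound}

\begin{proposition}\label{prop:upper}
For $A\in D^\infty$, $0\le k\le m$ and $0\le a<b$ we have $\|V_k(A)\|_{a,b}\le C\|A\|_{k,a,b}$.
\end{proposition}
\begin{proof}
By continuity it suffices to estimate $V_k(A)[K]$ for regular $K$ with $a<h<b$. Note that then $r<b$. Since $\nabla^2h=Q-p\,\mathrm{Id}$, \eqref{eq:Z} gives
\begin{align*}
q^{1-k}[\nabla^2h]_k^\perp=\sum_{j=0}^k(-1)^{k-j}\binom{m-j}{k-j}\frac{\cos^{k-j}\psi}{\sin^{k+1}\psi}\,Z_j(p).
\end{align*}
Fix a non-negative $\phi\in C_c^\infty((\frac12,4))$ with $\sum_{i\in\mathbb Z}\phi(2^i\,\cdot)=1$ on $(0,\infty)$. For $i\ge-1$ and $0\le j\le k$ put
\begin{align*}
Y=\phi(2^i\psi)\frac{\cos^{k-j}\psi}{\sin^{k+1}\psi}\,Z_j,\qquad E_i=\{u:\tfrac12\le2^i\psi\le4\},\qquad\epsilon=\min(2^{2-i},\pi/2).
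\end{align*}
Every $u$ lies in at most four of the sets $E_i$. By Lemma \ref{lem:mass}, it is therefore enough to prove
\begin{align}\label{eq:dyadic}
\Big|\int_{S^{n-1}}\partial_pA\;Y(p)\,du\Big|\le C\|A\|_{k,a,b}\int_{E_i}\Lambda\,du.
\end{align}
The field $Y$ is smooth and supported in $E_i$, and by \eqref{eq:Z}
\begin{align}\label{eq:Y}
0\le Y(p)\le Cq\epsilon^{-k}\Lambda,\qquad Y(r)\ge0,\qquad|\Div Y|\le C\epsilon^{-k-1}\Lambda.
\end{align}
The map $(p,r)$ sends $\supp Y$ to a compact subset of the open set $\Omega=\{a<p<r<b,\ \psi<\epsilon\}$.

Let $N=C\|A\|_{k,a,b}\epsilon^k$ with the constant of Lemma \ref{lem:long}. Fix a sign and put $G=\pm A+N\psi$. Then $S(G,\gamma)=\pm S(A,\gamma)-N\ell(\gamma)\le N\epsilon$ for every staircase $\gamma$ in $\Omega$. So the function
\begin{align*}
U(z)=\sup\{S(G,\gamma):\gamma\text{ a staircase in $\Omega$ ending at }z\}
\end{align*}
satisfies $0\le U\le N\epsilon$ on $\Omega$. Appending a segment to a staircase shows that $U-G$ is non-decreasing in $p$ and that $U$ is non-decreasing in $r$. Locally, $U$ becomes monotone in both variables after adding a multiple of $p$, so it is Lebesgue measurable. Near the image of $\supp Y$, the standard mollifications $U^\eta$ and $G^\eta$ thus satisfy
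\begin{align*}
0\le U^\eta\le N\epsilon,\qquad\partial_pU^\eta\ge\partial_pG^\eta,\qquad\partial_rU^\eta\ge0.
\end{align*}
Because $Y(p)$ and $Y(r)$ are non-negative, the divergence theorem gives
\begin{align*}
\int\partial_pG^\eta\;Y(p)\,du\le\int Y\big(U^\eta(p,r)\big)\,du=-\int U^\eta\Div Y\,du\le N\epsilon\int|\Div Y|\,du.
\end{align*}
Let $\eta\to0$. As $\partial_pG=\pm\partial_pA-N/q$, we obtain from \eqref{eq:Y}
\begin{align*}
\pm\int\partial_pA\;Y(p)\,du\le N\int\frac{Y(p)}q\,du+N\epsilon\int|\Div Y|\,du\le CN\epsilon^{-k}\int_{E_i}\Lambda\,du.
\end{align*}
This is \eqref{eq:dyadic}.
\end{proof}

\subsection{A lower bound}

\begin{proposition}\label{prop:lower}
Let $c\in C([0,\infty))$, $A_0,\dots,A_m\in D^\infty$, $\mu=V(c,A_0,\dots,A_m)$ and $0\le a<b$. Then
\begin{align*}
\sup_{[a,b]}|c|+\sum_{k=0}^m\|A_k\|_{k,a,b}\le C\|\mu\|_{a,b}.
\end{align*}
Moreover, let $M$ be the supremum of $|\mu|$ over the bodies of revolution in $\K_{a,b}$ with axis through the origin. Then for all complete $\gamma\in\Gamma_{a,b}$ of positive length
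\begin{align}\label{eq:revolution}
\sup_{[a,b]}|c|\le CM,\qquad|S(A_k,\gamma)|\le CM\ell(\gamma)^{k-m}.
\end{align}
\end{proposition}
\begin{proof}
The valuations $V_k(A_k)$ vanish on centered balls, so $\sup_{[a,b]}|c|\le CM\le C\|\mu\|_{a,b}$. After subtracting $\int c(h_K)\,du$ we may assume $c=0$.

\emph{Step 1: test bodies.} Let $\gamma\in\Gamma_{a,b}$ be complete of length $L\in(0,2]$. Parametrize its horizontal segments by length, as $y\mapsto(p(y),r(y))$ for $0\le y\le L$. Then $p$ is continuous, $r$ is a non-decreasing step function, and $p'=\sqrt{r^2-p^2}$. Thus $p''+p=0$ on each step, $p'$ jumps upwards between steps, and $p'(L)=0$. For $y\in[0,L]$ and $\theta\in[0,L/2]$ define $f:[0,\pi]\to[a,b]$ by
\begin{align*}
f(\vartheta)=\begin{cases}p(y)&\text{for }\vartheta\le\theta,\\ p(y+\vartheta-\theta)&\text{for }\theta\le\vartheta\le\theta+L-y,\\ p(L)&\text{for }\vartheta\ge\theta+L-y.\end{cases}
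\end{align*}
Note that $\theta+L-y\le3L/2<\pi$. The even $2\pi$-periodic extension of $f$ satisfies $f''+f\ge0$ as a distribution. Let $f_\eta=(1-\eta)f*\rho_\eta+\eta p(L)$, where $\rho_\eta$ is an even mollifier. For small $\eta$ we have $f_\eta''+f_\eta>0$, and $f_\eta=p(L)$ on $[1.55L,\pi]$. If $\vartheta(u)$ is the angle between $u$ and a fixed pole, then $h=f_\eta(\vartheta)$ is the support function of a smooth body of revolution $K_\eta\in\K_{a,b}$.

For this body, $q=|f_\eta'|$ and $[\nabla^2h]_k^\perp=\binom mk(f_\eta'\cot\vartheta)^k$. As $\eta\to0$, we have $f_\eta\to f$ uniformly and $f_\eta'\to f'$ boundedly almost everywhere. By \eqref{eq:defVk}, $\mu(K_\eta)$ therefore converges to the area of $S^m$ times
\begin{align*}
P(y,\theta):=\int_y^LG(z,\theta+z-y)\,dz,
\end{align*}
where
\begin{align*}
G(z,\vartheta):=\sum_{k=0}^m\binom mk\partial_pA_k(p(z),r(z))\,p'(z)\cos^k\vartheta\,\sin^{m-k}\vartheta.
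\end{align*}
Let $P^*$ be the supremum of $|P|$ on $[0,L]\times[0,L/2]$. We have shown that $P^*\le CM$.

The sphere contains $N\ge L^{-m-1}/C$ pairwise disjoint closed caps of radius $1.55L$. Define a function on $S^{n-1}$ to be a rotated copy of $h$ on each cap and to be $p(L)$ elsewhere. It is smooth with positive definite $Q$, so it is the support function of a smooth body in $\K_{a,b}$. By \eqref{eq:defVk}, the value of $\mu$ on this body is $N\mu(K_\eta)$. Hence also $P^*\le CL^{m+1}\|\mu\|_{a,b}$. Both assertions will thus follow from
\begin{align}\label{eq:recover}
|S(A_k,\gamma)|\le CL^{k-m}P^*.
\end{align}

\emph{Step 2: separating the components.} The span $E$ of the functions $\cos^k\theta\,\sin^{m-k}\theta$, $0\le k\le m$, is invariant under translations, so $P(y,\cdot)\in E$. If $F=\sum_kF_k\cos^k\theta\,\sin^{m-k}\theta$, then $F/\cos^m\theta$ is a polynomial in $\tan\theta$ with coefficients $F_k$. Since $L/2\le1$, rescaling gives
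\begin{align}\label{eq:coefficients}
|F_k|\le CL^{k-m}\sup_{[0,L/2]}|F|,\qquad\text{and hence}\qquad\sup_{[0,L/2]}|F'|\le CL^{-1}\sup_{[0,L/2]}|F|.
\end{align}
Now $P(L,\cdot)=0$, and $\partial_yP=-G-\partial_\theta P$ for all but finitely many $y$. Therefore
\begin{align*}
\sum_{k=0}^m\binom mkS(A_k,\gamma)\cos^k\theta\,\sin^{m-k}\theta=\int_0^LG(y,\theta)\,dy=P(0,\theta)-\int_0^L\partial_\theta P(y,\theta)\,dy.
\end{align*}
By the second inequality in \eqref{eq:coefficients}, the right hand side is bounded by $CP^*$ on $[0,L/2]$. The first inequality then gives \eqref{eq:recover}.
\end{proof}

\subsection{Extension to the classes $D_k$}

\begin{corollary}\label{cor:extension}
The map $V_k$ extends uniquely to continuous linear maps $D_k\to\CV_{(o)}$ and $D_k^0\to\CV_o$, and the second is a restriction of the first. The two maps in Theorem \ref{thm:main} satisfy \eqref{eq:equivalence} and \eqref{eq:revolution}. They are topological isomorphisms onto closed subspaces of $\CV_{(o)}$ and $\CV_o$.
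\end{corollary}
\begin{proof}
The extensions exist by Lemma \ref{lem:completion} and Proposition \ref{prop:upper}. They are compatible because the inclusions $D_k^0\subset D_k$ and $\CV_o\subset\CV_{(o)}$ are continuous. The inequalities of Propositions \ref{prop:upper} and \ref{prop:lower} extend by density. The last statement follows from \eqref{eq:equivalence}, since the domains are complete.
\end{proof}

For continuous densities the integral formula survives.

\begin{lemma}\label{lem:densities}
Let $\xi\in C(W)$ vanish on the diagonal, and put
\begin{align*}
A(p,r)=-\int_p^r\xi(y,r)\sin^k\psi(y,r)\frac{dy}{\sqrt{r^2-y^2}}.
\end{align*}
Then $A\in D_k$, and for smooth $K\in\K^n_{(o)}$
\begin{align}\label{eq:densities}
V_k(A)[K]=\int_{S^{n-1}}\xi(p,r)\,r^{-k}[\nabla^2h]_k^\perp\,du.
\end{align}
If $\xi$ extends continuously to the closure of $W$, then $A\in D_k^0$.
\end{lemma}
\begin{proof}
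We have $S(A,\gamma)=\int_\gamma\xi\sin^k\psi\,d\ell$. For complete $\gamma$, \eqref{eq:psi} gives
\begin{align}\label{eq:supBound}
|S(A,\gamma)|\le\ell(\gamma)^{k+1}\max_\gamma|\xi|.
\end{align}
If $\xi$ is smooth with compact support in $\{0<p<r\}$, then $A\in D^\infty$ and \eqref{eq:densities} is \eqref{eq:defVk}. A general $\xi$ is a locally uniform limit on $W$ of such functions. By \eqref{eq:supBound} and Lemma \ref{lem:completion}, their primitives converge to $A$ in $D_k$. Both sides of \eqref{eq:densities} converge as well, since $[\nabla^2h]_k^\perp$ is bounded.

If $\xi$ is continuous on the closure of $W$, then \eqref{eq:supBound} and uniform continuity give (D1) for $a=0$. Let $\gamma\in\Gamma_{0,b}$ satisfy $\max_\gamma p\le\delta<1$. Splitting $\gamma$ at $r=\sqrt\delta$, we find
\begin{align*}
|S(A,\gamma)|\le2\sup_{r\le\sqrt\delta}|\xi|+\frac{\delta}{\sqrt{\delta-\delta^2}}\sup_{r\le b}|\xi|.
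\end{align*}
As $\xi(0,0)=0$, this implies (D3).
\end{proof}

\section{Proof of the classification}\label{sec:classification}

\subsection{The polynomial case}

\begin{proposition}\label{prop:polynomial}
Let $\mu$ be a continuous, polynomial, $\SO(n)$-invariant valuation on $\K^n$. Then there are $c\in C([0,\infty))$ and $A_k\in D_k^0$ such that $\mu=V(c,A_0,\dots,A_m)$ on $\K^n_o$.
\end{proposition}
\begin{proof}
Let $\mathcal P$ be the space of polynomials in $p$ and $q^2=r^2-p^2$. Let $\mathcal R$ be the space of functionals on regular bodies of the form
\begin{align*}
K\mapsto\int c(h)\,du+\sum_{j=0}^m\int g_j[Q]_j^\perp\,du,
\end{align*}
where $c$ is a polynomial and $g_j\in q^2\mathcal P$. We show by induction on $j$ that $K\mapsto\int g[Q]_j\,du$ belongs to $\mathcal R$ for all $g\in\mathcal P$ and $0\le j\le n-1$. For $j=0$ this is clear. If $g=p^iq^{2l}$, regarded as a function of $(p,r)$, then $q^2\partial_rg=2lrg$. So by \eqref{eq:X}, almost everywhere,
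\begin{align*}
\Div(gX_j)=(j+1+2l)g[Q]_{j+1}-(n-1-j)pg[Q]_j+q^2\partial_pg\,[Q]_j^\perp-2lg[Q]_{j+1}^\perp.
\end{align*}
The left hand side has integral zero, and $q^2\partial_pg$ and $2lg$ lie in $q^2\mathcal P$. This completes the induction.

By Theorem \ref{thm:Alesker}, the restriction of $\mu$ to regular bodies belongs to $\mathcal R$. Expanding $[Q]_j^\perp=[\nabla^2h+p\,\mathrm{Id}]_j^\perp$, we write it as $\int c(h)\,du$ plus a sum of integrals \eqref{eq:densities} with densities in $r^kq^2\mathcal P$. Now apply Lemma \ref{lem:densities} and use that regular bodies are dense in $\K^n_o$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We need a version of \cite[Theorem A]{Al} for our domains. We prove it directly, using the kernels from Landau's proof of the Weierstrass approximation theorem.

\begin{lemma}\label{lem:approximation}
Let $\mu\in\CV_{(o)}$ and $0<a<b$, or let $\mu\in\CV_o$ and $0=a<b$. Then $\mu$ is a uniform limit on $\K_{a,b}$ of continuous, polynomial, $\SO(n)$-invariant valuations on $\K^n$.
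\end{lemma}
\begin{proof}
Put $\nu(K)=\mu(\conv(K\cup aB^n))$ for $K\in\K^n$, and $\nu(\emptyset)=0$. This is a continuous valuation on $\K^n$, and $K\mapsto\nu(K\cap\lambda B^n)$ is a valuation for every $\lambda>0$. The latter is continuous at $K$ unless $\lambda$ is the distance from $K$ to the origin, see \cite[Theorem 1.8.10]{Sch}. By dominated convergence,
\begin{align*}
\tilde\mu(K)=\int_b^{b+1}\nu(K\cap\lambda B^n)\,d\lambda
\end{align*}
is a continuous $\SO(n)$-invariant valuation on $\K^n$. It equals $\mu$ on $\K_{a,b}$ and vanishes on bodies disjoint from $(b+1)B^n$.

Let $R=2b+1$ and $P_N(x)=c_N(1-|x|^2/R^2)^N$, normalized to have integral $1$ over $RB^n$. Define
\begin{align*}
\mu_N(K)=\int_{\R^n}\tilde\mu(K+x)P_N(x)\,dx.
\end{align*}
The integrand vanishes outside $-K+(b+1)B^n$, so $\mu_N$ is a continuous $\SO(n)$-invariant valuation. It is polynomial because $\mu_N(K+y)=\int\tilde\mu(K+x)P_N(x-y)\,dx$. For $K\subset bB^n$ the integrand is supported in $RB^n$, where $(P_N)_N$ is a non-negative approximate identity. As $\tilde\mu$ is uniformly continuous on the bodies contained in $(b+R)B^n$, we get $\mu_N\to\mu$ uniformly on $\K_{a,b}$.
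\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:revolution}]
By Corollary \ref{cor:extension}, the two maps satisfy \eqref{eq:equivalence} and are topological isomorphisms onto closed subspaces. By Proposition \ref{prop:polynomial} and Lemma \ref{lem:approximation}, these subspaces are dense. This proves the theorem.

Suppose that $\mu=V(c,A_0,\dots,A_m)$ vanishes on the bodies of revolution with axis through the origin. Then \eqref{eq:revolution}, applied to horizontal segments ending on the diagonal, gives $c=0$ and $A_k=0$ for all $k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:homogeneous}}

We consider functions of the form $A(p,r)=r^sF(p/r)$, where $F\in C((0,1])$ and $F(1)=0$.

\begin{lemma}\label{lem:homogeneous}
Such a function $A$ belongs to $D_k$ if and only if $F\in C^1((0,1))$ and
\begin{align*}
\zeta(t):=(1-t^2)^{(1-k)/2}F'(t)\to0\quad\text{as }t\to1.
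\end{align*}
If this holds and $s>0$, then $A\in D_k^0$ if and only if $\zeta$ satisfies \eqref{eq:CLM}.
\end{lemma}
\begin{proof}
If $F$ has the stated properties, then $A$ is the function associated with $\xi=r^s\zeta(p/r)$ in Lemma \ref{lem:densities}, so $A\in D_k$.

For the converse, fix $t=\cos\psi\in(0,1)$ and put $\kappa=(1-t^2)/2$. Approximate the segment $\{(tr,r):1\le r\le e^\kappa\}$ uniformly by staircases $\gamma_i$ in $W_{t,2}$ with the same endpoints. Then $\ell(\gamma_i)\to\frac t2\sin\psi<\psi$. If $G=r^sH(p/r)$ with $H\in C^1((0,1))$, then $S(G,\gamma_i)\to tH'(t)\int_1^{e^\kappa}r^{s-1}dr$. Hence
\begin{align}\label{eq:ray}
t(1-t^2)|H'(t)|\le C_s\lim_{i\to\infty}|S(G,\gamma_i)|\le C_s|G|_{t,2}.
\end{align}
Let $A\in D_k$, and let $\rho_j$ be smooth probability densities supported in $(1,1+1/j)$. Then $G_j=\int A_\lambda\,\rho_j(\lambda)\,d\lambda$ has the form $r^sF_j(p/r)$ with $F_j$ smooth, and $F_j\to F$ pointwise. By (D2), $|G_j-A|_{a,2}\to0$ for $0<a<1$. Applying \eqref{eq:ray} to the differences $G_j-G_l$ shows that $(F_j')_j$ converges locally uniformly on $(0,1)$. So $F\in C^1((0,1))$, and \eqref{eq:ray} applies to $A$ itself. Completing $\gamma_i$ by a segment of length $\psi$ and using (D1), we obtain $(1-t^2)F'(t)=o(\psi^{k+1})$ as $t\to1$. This says that $\zeta(t)\to0$.

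Now let $s>0$. Since $\zeta(t)=(1+O(t^2))F'(t)$ as $t\to0$, condition \eqref{eq:CLM} is equivalent to
\begin{align}\label{eq:conditionF}
\lim_{t\to0}tF'(t)=0\quad\text{and}\quad F(t)\text{ has a finite limit $F_0$ as }t\to0.
\end{align}
If (D3) holds, then the first statement follows from \eqref{eq:ray}, and the second follows by considering horizontal segments at height $r=1$.

Conversely, assume \eqref{eq:conditionF}. Write $\zeta$ as the sum of a continuous function supported in $[\frac14,1]$ and one supported in $(0,\frac12]$. The first summand gives an element of $D_k^0$ by the last statement of Lemma \ref{lem:densities}. So we may assume $F=0$ on $[\frac12,1]$. The functions $H=F-F_0$ and $J(t)=tH'(t)-sH(t)$ are bounded on $(0,1]$ and tend to $0$ as $t\to0$. The function $r^sH(p/r)$ has the same sums as $A$, so by \eqref{eq:byParts}
\begin{align*}
S(A,\gamma)=r^sH(p/r)\Big|_{z_0}^{z_1}+\int_\gamma r^{s-1}J(p/r)\,dr.
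\end{align*}
Since $s>0$, this is bounded on $\Gamma_{0,b}$. By dominated convergence it tends to $0$ uniformly as $\max_\gamma p\to0$, which is (D3). Finally, $A$ vanishes on complete staircases of length at most $\pi/3$, so (D1) holds for $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homogeneous}]
The existence of $\mu$ follows from Lemma \ref{lem:densities}, and its uniqueness from the density of smooth bodies.

Let $\mu=V(c,A_0,\dots,A_m)$ and $\lambda>0$. The valuation $K\mapsto\mu(\lambda K)$ corresponds to the functions $c(\lambda p)$ and $A_k(\lambda p,\lambda r)$. This follows from \eqref{eq:defVk} if $A_k\in D^\infty$, and by continuity in general. As $V$ is injective, $\mu$ is homogeneous of degree $s$ if and only if $c$ and all $A_k$ are. Theorem \ref{thm:main} and Lemmas \ref{lem:homogeneous} and \ref{lem:densities} now give the representation and the uniqueness of $c,\zeta_0,\dots,\zeta_m$.

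If $\mu\in\CV_o$ is homogeneous of degree $s$, then $\lambda^s\mu(K)\to\mu(\{0\})$ as $\lambda\to0$. For $s\le0$ this forces $\mu$ to be constant. For $s>0$, Theorem \ref{thm:main} shows that $\mu\in\CV_o$ if and only if $A_k\in D_k^0$ for all $k$. By Lemma \ref{lem:homogeneous}, this is equivalent to \eqref{eq:CLM}.
\end{proof}

\end{document}
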